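\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{corol}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\af}{\mathbf A_f}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\sT}{\mathsf T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\br}{\bar\rho}
\newcommand{\ep}{\varepsilon}
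\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\length}{length}

\title[The Bloch--Kato formula at non-ordinary primes]{On the Bloch--Kato formula for Hilbert modular forms at non-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tamiozzo proved one inequality in the Bloch--Kato formula, in analytic rank zero and one, for the base change of a Hilbert newform of parallel weight two to a CM extension $K/F$. We prove that it is an equality when $p>4[F:\Q]$ is non-anomalous and $F$ is $p$-rational. The form need not be ordinary, and $p$ need not split in $F$ or in $K$. The proof rests on congruences modulo $p$ between Hermitian theta series of weight two and cusp forms of weight $p+1$ on $U(2,2)$, and uses no Iwasawa theory.
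\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{} Let $F$ be a totally real field of degree $d>1$ and $f$ a Hilbert newform of parallel weight two, squarefree level $\n$ and trivial central character, with Hecke eigenvalues $\lambda_f(T_v)$. Fix a prime $\p\mid p$ of its Hecke field. Let $\OO$ be the completed ring of integers, $\varpi$ a uniformiser and $\F$ the residue field. Let $T(f)$ be a self-dual lattice in the $\p$-adic Galois representation of $f$, and put $A(f)=T(f)\otimes\Q_p/\Z_p$ and $\br=T(f)/\varpi$. Let $K/F$ be a CM extension in which the prime factors of $\n$ are inert. The Bloch--Kato conjecture relates the Selmer group $\Sel(K,A(f))$ to the leading term of $L(f_K,s)$ at $s=1$.

\subsection{} We keep the normalisations of \cite{Tam}. In the \emph{definite case} the number of prime factors of $\n$ has the parity of $d$. Then $f$ transfers to a form on a totally definite quaternion algebra, scaled to be integral and non-zero modulo $\varpi$. Let $a(f)$ be the sum of its values at the special points attached to $\OO_K$. By S.~Zhang's formula \cite{Zh04}, the algebraic part $L^{alg}(f_K,1)$ of the central value, taken with respect to the Gross period, has valuation $2v_\p(a(f))$. In the opposite, \emph{indefinite case}, CM points on a Shimura curve give a class $c\in\Sel(K,T(f))$ which is non-zero exactly when $L'(f_K,1)\neq0$. We write $v_\p(c)$ for its index of divisibility.

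\subsection{} We say that $F$ is \emph{$p$-rational} if $p$ does not divide its class number and the map $\OO_F^\times\otimes\F_p\to\prod_{v\mid p}\OO_{F_v}^\times\otimes\F_p$ is injective. Our main result is the following.

\begin{teo}\label{main}
Assume that:
\begin{enumerate}
\item $\n$, $\mathrm{disc}(K/F)$ and $p$ are pairwise coprime, and $p$ is unramified in $F$;
\item the image of $\br$ contains $SL_2(\F_p)$;
\item for $\q\mid\n$ we have $\Nm\q\not\equiv-1\pmod p$, and $\br$ is ramified at $\q$ if $\Nm\q\equiv1\pmod p$;
\item $p>4d$;
\item $\lambda_f(T_v)^2\not\equiv1\pmod\p$ for every $v\mid p$;
\item $F$ is $p$-rational.
\end{enumerate}
Then the following hold.
\begin{description}
\item[Definite case] if $L(f_K,1)\neq0$, then $\length_\OO\Sel(K,A(f))=v_\p(L^{alg}(f_K,1))$.
\item[Indefinite case] if $L'(f_K,1)\neq0$, then $\length_\OO\Sel(K,A(f))/\mathrm{div}=2v_\p(c)$.
\end{description}
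\end{teo}

Under (1)--(3), and for $p>3$, Tamiozzo \cite[Theorem 1.5]{Tam} proved the inequalities $\le$. He also showed that they are equalities if an analogue of Ribet's converse to Herbrand's theorem \cite{Rib76} holds, and he left this analogue open. It concerns \emph{admissible} forms $h$ modulo $\p$: these are the eigenforms congruent to $f$ on the totally definite algebras whose discriminant $\fD_h$ is $\n$ times a product of admissible primes. Theorem \ref{main} is therefore a consequence of the next statement, where $a(h)\in\F$ is the sum of $h$ over the special points and the Selmer group is recalled in \ref{selmer}.

\begin{teo}\label{ribet}
Assume (1)--(6). If $h$ is an admissible form modulo $\p$ and $\Sel_{(\fD_h/\n)}(K,\br)=0$, then $a(h)\neq0$.
\end{teo}

\subsection{} Condition (5) is automatic at each $v$ where $f$ is not ordinary. Condition (6) involves neither $f$ nor $K$, and is a finite computation for given $(F,p)$. For $F=\Q(\sqrt5)$ it fails only at Wall--Sun--Sun primes, of which none is known.

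\subsection{} Over $\Q$, formulas of this kind are known at ordinary and non-ordinary primes through Iwasawa main conjectures \cite{SU14,Zha14,JSW17,BSTW24,CLW26}. For elliptic curves over $\Q$ the full formula in rank at most one has recently been announced \cite{OAIb}. Over totally real fields, the available lower bounds for Selmer groups come from Wan's divisibility \cite{Wan15}, which requires $f$ to be ordinary above $p$. The recent rank one formula of H.~Li \cite{Li26} also assumes ordinarity, as well as a main conjecture. To our knowledge, Theorem \ref{main} gives the first such equalities at non-ordinary primes for forms which do not come from $\Q$ and have no complex multiplication.

\subsection{} We outline the proof of Theorem \ref{ribet}. The theta lift of $h$ to $U(2,2)$ is a Hermitian modular form of weight two. Its non-singular Fourier coefficients detect $h$, while its singular ones are multiples of $a(h)$. If $a(h)=0$ it is thus a non-zero cusp form modulo $p$. We multiply it by a form of weight $p-1$ with constant expansion and lift the product to characteristic zero. The Galois representations which appear have Hodge--Tate weights $0,1,p-1,p$, and Ribet's method produces a class in $H^1(K,\br)$. The main local point is that this class is \emph{flat} at $p$, once a suitable part of the Hecke algebra at $p$ has been selected (Propositions \ref{theta} and \ref{kisin}). This is what replaces ordinarity.

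At admissible primes the class is controlled only if the monodromy is non-zero, which never happens for $\br$. We therefore work with deformations of $h$ over $\F[t]/(t^n)$. Patching and the reciprocity laws show that $a(h)=0$ forces the period to vanish on arbitrarily long deformations with non-zero monodromy.

Several ideas have precedents. Non-tempered lifts were used to construct Selmer classes in \cite{SU06,BC09}. The link between the cuspidality of a theta lift and a central value goes back to \cite{BS91}. Theta congruences with Galois blocks of sizes $2+1+1$ also underlie the converse theorem over $\Q$ announced in \cite{OAIa}; see \cite{Notes}. Limits along auxiliary primes were combined with bipartite Euler systems by Sweeting \cite{Swe20}. The form of weight $p-1$ is built as in \cite{BN07}, and the local analysis starts from \cite{GLS14,Bar20}.

\subsection{} One expects the equalities under (1)--(3) alone, and we do not prove this. Condition (4) enters through a lifting theorem of Lan and Suh, and (5) separates $\br$ from the two characters in the congruence locally at $p$. Condition (6) rules out extensions between these two characters, and seems the hardest to remove. As in \cite{Tam}, we do not compare the Gross period with the period of Bloch and Kato. We use Mok's classification \cite{Mok15} for $U(2,2)$, and so depend on the results on the trace formula on which it relies.

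\subsection{Structure of the paper} Sections 2 and 3 introduce Selmer groups, deformation rings and toric periods. Section 4 reduces Theorem \ref{ribet} to a bound on the length of certain deformations. Section 5 constructs the cusp form, Section 6 contains the $p$-adic Hodge theory, and Section 7 proves the bound. Section 8 records a consequence.

\subsection{Notation and conventions} We assume (1)--(6) throughout, so $p\ge11$. We identify $\bar\Q_p$ with $\mathbf C$ and enlarge $\OO$ whenever convenient. The absolute Galois group of $L$ is $\Gamma_L$, and $Fr$ is a geometric Frobenius. The cyclotomic character is $\ep$, and $\ep^{-1}$ has Hodge--Tate weight $1$. A finite local Galois module is \emph{flat} if it is the generic fibre of a finite flat group scheme, and an extension class is flat if the extension is. The letter $\Lambda$ always denotes a ring $\F[t]/(t^n)$.

\section{Deformations and Selmer groups}

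\subsection{} A prime $\ell\nmid p$ of $F$ is \emph{admissible} if it is inert in $K$, if $\Nm\ell^2\not\equiv1\pmod p$, and if $\br$ is unramified at $\ell$ with arithmetic Frobenius eigenvalues $\pm(1,\Nm\ell)$. We allow $\ell\mid\n$. By (3), each factor of $\n$ at which $\br$ is unramified is admissible; let $\n_0$ be the product of the others. A \emph{level} is a squarefree product $\fc$ of admissible primes. It is \emph{definite} if the number of prime factors of $\n_0\fc$ has the parity of $d$, and \emph{indefinite} otherwise.

A \emph{Taylor--Wiles set} is a finite set $Q$ of primes $\q$ of $F$, split in $K$, such that $\Nm\q\equiv1\pmod p$ and $\br(Fr_\q)$ has distinct eigenvalues $\alpha_\q,\alpha_\q^{-1}$. We fix a choice of $\alpha_\q$, and let $\Delta_\q$ be the maximal $p$-quotient of $(\OO_F/\q)^\times$.

\subsection{}\label{selmer} Let $R_Q(\fc)$ be the ring classifying deformations of $\br$ with determinant $\ep$ which are flat at $p$, unramified outside $p\n_0\fc Q$, and of the form $\left(\begin{smallmatrix}\mu\ep&*\\0&\mu\end{smallmatrix}\right)$ at each $\q\mid\n_0\fc$, with $\mu$ unramified and $\mu^2=1$. A \emph{point} of $R_Q(\fc)$ is such a deformation $\rho$ over a ring $\Lambda$. At $\q\mid\n_0\fc$, a generator of the pro-$p$ tame inertia acts on $\rho$ by $\left(\begin{smallmatrix}1&N_\q\\0&1\end{smallmatrix}\right)$. The element $N_\q$ is a unit if $\q\mid\n_0$.

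Let $\Sel_\fc(\rho)\subset H^1(K,\rho)$ consist of the classes which are flat at $p$, lie in the image $H^1_{ord}$ of $H^1(K_\q,\Lambda(1))$ for $\q\mid\n_0\fc$, and are unramified at the other places outside $Q$. At places above $Q$ the local $H^1$ vanishes, because $\alpha_\q\neq1$. For $\fc=\fD_h/\n_0$, the group $\Sel_\fc(\br)$ is the one in Theorem \ref{ribet}, by \cite[\S4]{Tam}. We call $\fc$ a \emph{core} level if it is definite and $\Sel_\fc(\br)=0$.

\begin{lem}\label{sellem}
\begin{enumerate}
\item If $\Sel_\fc(\br)=0$, then $\Sel_\fc(\rho)=0$ for every point $\rho$ of $R_Q(\fc)$.
\item For admissible $\ell\nmid\fc$, the difference $\dim\Sel_{\fc\ell}(\br)-\dim\Sel_\fc(\br)$ is $1$ if $\loc_\ell$ kills $\Sel_\fc(\br)$, and $-1$ otherwise.
\item A non-zero class in $H^1(K,\br)$ has non-zero localisation at infinitely many admissible primes.
\end{enumerate}
\end{lem}

\begin{proof}
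Since $H^0(K,\br)=0$, a class killed by $t$ comes from a class in $H^1(K,\br)$ through $\br\simeq\rho[t]$. If the first class is in $\Sel_\fc(\rho)$, the second is in $\Sel_\fc(\br)$. Indeed, flatness passes to submodules, and $H^1_{ord}$ is the kernel of the map to $\mathrm{Hom}(\Gamma_{K_\q},\Lambda)$. This proves (1). The other statements are \cite[Corollary 2.2.10]{How06} and \cite[Lemma 7.4]{Tam}.
\end{proof}

\subsection{}\label{atp} Let $v\mid p$. For an eigenform of parallel weight two and level prime to $v$ with residual representation $\br$, the $T_v$-eigenvalue modulo $\varpi$ depends only on $\br$. It is the eigenvalue of arithmetic Frobenius on the unramified constituent of $\br|_{\Gamma_{F_v}}$ if there is one, and zero otherwise. We denote it by $a_v$. By (5) we have $a_v^2\neq1$. Hence, for $w\mid p$, neither $1$ nor $\ep$ is a constituent of $\br|_{\Gamma_{K_w}}$.

\section{Quaternionic forms and toric periods}

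\subsection{} Let $\fc$ be definite. Let $B\supset K$ be the totally definite quaternion algebra of discriminant $\n_0\fc$, and $\OO_B\supset\OO_K$ a maximal order. Consider the $F$-groups $G_B=B^\times/F^\times$ and $T_K=K^\times/F^\times$. For $\q\in Q$, identify $\OO_{B,\q}$ with a matrix algebra in which $K_\q$ is diagonal. Let $U_Q\subset G_B(\af)$ be the image of the elements of $\hat\OO_B^\times$ which, modulo each $\q\in Q$, are upper triangular with diagonal ratio trivial in $\Delta_\q$. Put
\[
M_Q(\fc)=\OO[G_B(F)\backslash G_B(\af)/U_Q]_\m ,
\]
where $\m$ is generated by $\varpi$, by $T_u-\lambda_f(T_u)$ for almost all $u$, and by $U_\q-\alpha_\q$ for $\q\in Q$. This is an $R_Q(\fc)$-module. All stabilisers here and below have order prime to $p$, since $[K(\zeta_p):K]=p-1>2$.

\begin{prop}\label{patch}
\begin{enumerate}
\item If $M_\emptyset(\fc)\neq0$, then $M_Q(\fc)$ is free of rank one over $R_Q(\fc)$ for every $Q$.
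\item Let $\mathcal C$ be a finite set of such levels, and $\mathcal L$ the set of their prime factors. There are Taylor--Wiles sets $Q_j$, $j\ge1$, of constant cardinality, and a ring
\[
R_\infty=\F[[x_1,\dots,x_s,\ a_\ell,N_\ell\ (\ell\in\mathcal L)]]/(a_\ell N_\ell)
\]
which surjects onto the framed deformation rings modulo $\varpi$ with auxiliary set $Q_j$ and no condition at $\mathcal L$. For $\fc\in\mathcal C$ put
\[
R_\infty(\fc)=R_\infty/(a_\ell\ (\ell\mid\fc),\ N_\ell\ (\ell\nmid\fc)).
\]
The induced quotient of $R_\infty(\fc)$ is the framed version of $R_{Q_j}(\fc)/\varpi$, and the kernel tends to $0$ as $j\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
This is the Taylor--Wiles method in the form due to Diamond and Kisin \cite{Dia97,Kis09,Tay06}; we check that it applies. The framed local deformation rings above $p$ and at $\n_0$ are formally smooth. At an admissible $\ell$, the unrestricted ring is formally smooth over $\OO[[a_\ell,N_\ell]]/(a_\ell N_\ell)$. Its components $a_\ell=0$ and $N_\ell=0$ are the conditions imposed when $\ell\mid\fc$ and when $\ell\nmid\fc$. The Taylor--Wiles primes may be taken split in $K$, since $\br(\Gamma_K)$ contains $SL_2(\F_p)$, and the same sets serve for every $\fc$.

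The patched module of level $\fc$ is maximal Cohen--Macaulay over a regular ring. It is therefore free, and its rank is one by multiplicity one in characteristic zero. This gives (2), after passing to a subsequence, and (1) for $Q=\emptyset$. In general $M_Q(\fc)$ is free over $\OO[\prod\Delta_\q]$, and reducing $M_Q(\fc)$ and $R_Q(\fc)$ modulo the augmentation ideal gives $M_\emptyset(\fc)$ and $R_\emptyset(\fc)$. Nakayama's lemma and a comparison of ranks give (1).
\end{proof}

\subsection{} For $\xi\in G_B(\af)$ let $z(\xi)\in M_Q(\fc)$ be the sum of the points $[\tau\xi]$, with $\tau$ running over $T_K(F)\backslash T_K(\af)/(T_K(\af)\cap\xi U_Q\xi^{-1})$. Let $\xi_0$ have components $\left(\begin{smallmatrix}1&\varpi_\q^{-1}\\0&1\end{smallmatrix}\right)$ at $\q\in Q$ and $1$ elsewhere, and put $z=z(\xi_0)$. If $M_\emptyset(\fc)\neq0$, we define
\[
\theta_Q(\fc)\in R_Q(\fc)
\]
to be the coordinate of $z$ in a basis of $M_Q(\fc)$. It is well defined up to a unit. A point $\rho$ gives a map $g_\rho:M_Q(\fc)\to M_Q(\fc)\otimes\Lambda\simeq\Lambda$, that is, a $\Lambda$-valued form which is non-zero modulo $t$. It is an eigenform for every operator commuting with $R_Q(\fc)$, and $g_\rho(z)$ is the value of $\theta_Q(\fc)$ at $\rho$.

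\begin{lem}\label{test}
For every $\xi$ we have $g_\rho(z(\xi))\in\Lambda\,g_\rho(z)$.
\end{lem}

\begin{proof}
Send the characteristic function of $T_K(\af)\xi U_Q$ to $z(\xi)/\#(T_K(F)\cap\xi U_Q\xi^{-1})$. This map is Hecke equivariant, and its source is a tensor product of local modules. It is enough to show that each local module is generated by the orbit of $\xi_0$ modulo the eigenvalue relations of $g_\rho$.

At $u\mid\n_0\fc$ there are two orbits, exchanged by a uniformiser of $B_u$. At $u\nmid\n_0\fc Q$, the orbits on the vertices of the tree are indexed by the distance $i\ge0$ to the set of vertices whose order contains $\OO_{K,u}$. The operator $T_u$ sends orbit $i$ to orbit $i+1$ plus a combination of earlier ones.

At $\q\in Q$ the cosets form a $\Delta_\q$-torsor over the oriented edges, and $U_\q$ moves an edge one step forward. Up to $\Delta_\q$, the orbits are: the two orientations $A^\pm$ of the apartment of $T_K$, and for $i\ge0$ the edges $O_i$ and $I_i$ pointing away from it and towards it at distance $i$. The orbit of $\xi_0$ is $O_0$. We have $U_\q O_i=O_{i+1}$ and $(U_\q-1)A^\pm=\sum_{\delta\in\Delta_\q}\delta O_0$. Moreover $U_\q I_i$ is a combination of $O_i$ and $I_{i-1}$, or of $O_0$ and $A^\pm$ if $i=0$. Since $\alpha_\q$ and $\alpha_\q-1$ are units, $O_0$ generates.
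\end{proof}

\section{Reciprocity laws and a d\'evissage}

The following theorem will be proved in Section 7. In this section we deduce Theorem \ref{ribet} from it.

\begin{teo}\label{bound}
Let $\fc$ be a core level with $M_\emptyset(\fc)\neq0$, and let $m,a\ge0$. There is a constant $C$ with the following property. Suppose that $\#Q\le m$, and that $\rho$ is a point of $R_Q(\fc)$ over $\F[t]/(t^n)$ at which $\theta_Q(\fc)$ vanishes and each $N_\ell$, $\ell\mid\fc$, divides $t^a$. Then $n\le C$.
\end{teo}

\subsection{} Let $\fb$ be an indefinite level. Consider the Shimura curve of discriminant $\n_0\fb$ and level $U_Q$, taken modulo the centre. Let $\cH$ be the localisation at $\m$ of the Tate module of its Jacobian, tensored with $\OO$. The CM divisor defined by the same formula as $z$ has a Kummer class $\kappa\in H^1(K,\cH)$. For a point $\rho$ of $R_Q(\fb)$, the module $\cH_\Lambda=\cH\otimes_{R_Q(\fb)}\Lambda$ has the form $\rho\otimes_\Lambda\cH'$ with trivial Galois action on $\cH'$, by \cite{Cay94}. We define its Selmer group as in \ref{selmer}.

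The \emph{neighbours} of $\fb$ are the definite levels $\fb/\ell$ and $\fb\ell$. If $\rho$ is also a point of $R_Q(\fc)$ for the neighbour $\fc$ at $\ell$, then $\rho|_{\Gamma_{K_\ell}}=\Lambda\oplus\Lambda(1)$. In this case $H^1(K_\ell,\cH_\Lambda)=H^1_{ur}\oplus H^1_{ord}$, and both summands are isomorphic to $\cH'$.

\begin{prop}\label{recip}
\begin{enumerate}
\item The image of $\kappa$ lies in $\Sel_\fb(\cH_\Lambda)$.
\item If $\fc=\fb/\ell$, there is an isomorphism $M_Q(\fc)\otimes\Lambda\to H^1_{ord}(K_\ell,\cH_\Lambda)$ taking $z$ to $\loc_\ell\kappa$.
\item If $\fc=\fb\ell$, there is a surjection $M_Q(\fc)\otimes\Lambda\to H^1_{ur}(K_\ell,\cH_\Lambda)$ taking $z$ to $\loc_\ell\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
These are the reciprocity laws of \cite{BD05}; for the geometry over $F$ see \cite[\S\S1--2]{Nek12} and \cite[\S4]{LT20}. We recall the integral statements, to make clear that coefficients in $\Lambda$ are allowed.

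At $\q\mid\n_0\fb$ the Jacobian has split toric reduction over $K_\q$. If $X$ is the $\m$-part of the character group, there is an exact sequence $0\to X^\vee(1)\to\cH\to X\to0$, and Kummer classes come from $H^1(K_\q,X^\vee(1))$. The Jacobian has good reduction at the other primes outside $Q$. This gives (1).

Inertia at $\q$ acts through the monodromy map $X\to X^\vee$, whose cokernel is the $\m$-part $\Phi$ of the component group. For $\q=\ell\mid\fb$, the Cherednik--Drinfeld description of the dual graph gives
\[
\Phi\simeq M_Q(\fb/\ell)/(T_\ell^2-(\Nm\ell+1)^2),
\]
and the CM divisor specialises to $z$, up to a unit. In the situation of (2), both the monodromy and $T_\ell^2-(\Nm\ell+1)^2$ vanish after tensoring with $\Lambda$. Hence $M_Q(\fc)\otimes\Lambda\simeq\Phi\otimes\Lambda=X^\vee\otimes\Lambda=H^1_{ord}$. This identification takes the specialisation of a point to its Kummer class.

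For (3), the supersingular locus modulo $\ell$ is the quaternionic set of level $\fb\ell$, and the CM divisor reduces to $z$, up to a unit. The resulting map $M_Q(\fb\ell)\to H^1_{ur}(K_\ell,\cH)$ is onto by Ihara's lemma \cite[Proposition 4.8]{LT20}, which holds under (2) by \cite[Theorem 1.1]{MS21}.
\end{proof}

\begin{corol}\label{transfer}
Let $\fc_1=\fb/\ell_1$ and $\fc_2$ be core neighbours of $\fb$, with $M_\emptyset(\fc_1)\neq0$. Then $M_\emptyset(\fc_2)\neq0$. If $\rho$ is a point of $R_Q(\fb)$, $R_Q(\fc_1)$ and $R_Q(\fc_2)$, then $\theta_Q(\fc_1)$ vanishes at $\rho$ if and only if $\theta_Q(\fc_2)$ does.
\end{corol}

\begin{proof}
The first claim follows from Proposition \ref{recip} applied to $\br$. For the second, part (2) for $\fc_1$ shows that $\cH'\simeq\Lambda$. So $\cH_\Lambda\simeq\rho$, and the map attached to $\fc_2$ is an isomorphism too. Localisation at the prime $\ell_i$ by which $\fc_i$ differs from $\fb$ is injective on $\Sel_\fb(\rho)$, because its kernel lies in $\Sel_{\fc_i}(\rho)=0$. Thus each vanishing is equivalent to that of $\kappa$.
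\end{proof}

\subsection{Proof of Theorem \ref{ribet}} Put $\fc=\fD_h/\n_0$. This is a core level, and $M_\emptyset(\fc)\neq0$. For each $\ell\mid\fc$, the groups $\Sel_{\fc/\ell}(\br)$ and $\Sel_{\fc\ell'}(\br)$, for any admissible $\ell'\nmid\fc$, are lines by Lemma \ref{sellem}. By the same lemma we can choose $\ell'$ and then $\ell''$ such that
\[
\fc'=\fc\ell'/\ell\qquad\text{and}\qquad\fc''=\fc\ell'\ell''
\]
are core levels. The three levels $\fc,\fc',\fc''$ are neighbours of $\fb=\fc\ell'$. Apply Proposition \ref{patch} to the set $\mathcal C$ of all levels obtained in this way, together with $\fc$. For $\mathfrak e\in\mathcal C$, lift $\theta_{Q_j}(\mathfrak e)$ to $R_\infty(\mathfrak e)$. By compactness, we may assume that these lifts converge to an element $\theta(\mathfrak e)$.

An \emph{arc} is a local homomorphism $x:R_\infty(\mathfrak e)\to\F[[t]]$, after a finite extension of $\F$. For each $n$ and all large $j$, the reduction of $x$ modulo $t^n$ gives a point of $R_{Q_j}(\mathfrak e)$, at which $\theta_{Q_j}(\mathfrak e)$ takes the value $x(\theta(\mathfrak e))$. By Theorem \ref{bound}, no arc kills $\theta(\mathfrak e)$ without killing $\prod_{\q\mid\mathfrak e}N_\q$. Now $R_\infty(\mathfrak e)$ is a power series ring over $\F$, and these $N_\q$ are among its variables. Hence
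\begin{equation}\label{monomial}
\theta(\mathfrak e)\text{ is a unit times a monomial in the }N_\q,\ \q\mid\mathfrak e .
\end{equation}

Fix $\ell\mid\fc$. The locus $N_{\ell'}=N_{\ell''}=0$ in $\mathrm{Spec}\,R_\infty(\fc'')$ is the locus $a_{\ell'}=a_{\ell''}=0$ in $\mathrm{Spec}\,R_\infty(\fc)$. By Corollary \ref{transfer}, the functions $\theta(\fc)$ and $\theta(\fc'')$ vanish on the same arcs in it. By \eqref{monomial}, $\theta(\fc)$ is not identically zero there. So neither $N_{\ell'}$ nor $N_{\ell''}$ divides $\theta(\fc'')$. The same argument with $\fc'$ in place of $\fc$ shows that $N_\ell$ does not divide $\theta(\fc'')$. By \eqref{monomial} again, $\theta(\fc'')$ is not identically zero on $N_\ell=N_{\ell'}=N_{\ell''}=0$. The same is then true of $\theta(\fc)$, so $N_\ell\nmid\theta(\fc)$.

This holds for all $\ell\mid\fc$. Hence $\theta(\fc)$ is a unit, and so is $\theta_{Q_j}(\fc)$ for large $j$. The residual eigenform of level $U_{Q_j}$ is a linear combination of translates of $h$. Its value on $z$ is thus a combination of the $h(z(\xi))$, and lies in $\F\,a(h)$ by Lemma \ref{test} with $Q=\emptyset$. Therefore $a(h)\neq0$. \qed

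\section{Hermitian theta series}

\subsection{} Let $G=U(2,2)$ be the unitary group over $F$ of the form $\left(\begin{smallmatrix}0&1_2\\-1_2&0\end{smallmatrix}\right)$ on $K^4$. Its Siegel parabolic $P$ is generated by the elements $m(A)=\diag(A,{}^t\!\bar A^{-1})$ and $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, with $A\in GL_2(K)$ and $b$ Hermitian. Let $\psi$ be the standard additive character of $\mathbf A_F/F$ and $\mathfrak d$ the different of $F$. The stabiliser $G_u^\circ$ of $\OO_{K,u}^2\oplus\mathfrak d\OO_{K,u}^2$ is a special maximal compact subgroup of $G(F_u)$. It is hyperspecial if $u$ is unramified in $K$.

For even $k$, a \emph{form of weight $k$} is a holomorphic automorphic form on $G$, of type $(\det^{k/2},\det^{-k/2})$ at each real place and invariant under $G_v^\circ$ for $v\mid p$. Such a form $\Phi$ has Fourier coefficients $a_\Phi(S,\gamma)$, indexed by semi-positive Hermitian matrices $S$ and by $\gamma\in G(\af)$. For $A\in GL_2(K\otimes\Q_p)$ and $\gamma\in G(\af^p)$ put
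\[
c_\Phi(S,A,\gamma)=|\det A|^{-k/2}a_\Phi(S,m(A)\gamma),
\]
where $|\cdot|$ is the normalised absolute value on the adeles of $K$. We call $\Phi$ \emph{integral} if these numbers lie in $\bar\Z_p$, and we call their residues the \emph{reduction} of $\Phi$. By weak approximation it is enough to consider $A=1$, so these are the usual notions defined by $q$-expansions.

If $W$ is a totally definite Hermitian space of even dimension $k$, the Weil representation $\omega$ of $G$ with trivial splitting character acts on Schwartz functions on $W^2$ by
\[
\omega(m(A))\phi(x)=|\det A|^{k/2}\phi(xA),\qquad \omega(n(b))\phi(x)=\psi(\tr b\,(x,x))\phi(x),
\]
where $(x,x)$ is the Gram matrix. With Gaussians at infinity and self-dual lattices at $p$, it gives theta series of weight $k$. The group $G(\af^p)$ preserves $\bar\Z_p$-valued functions, since Fourier transforms away from $p$ do.

\begin{lem}\label{hasse}
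There is an integral form $\mathrm{Ha}$ of weight $p-1$ whose reduction is $0$ for $S\neq0$ and $\nu(\gamma)$ for $S=0$. Here $\nu$ is a character of $G(\af^p)$, trivial on unipotent elements, with $\nu(m(A))=|\det A|^{(p-1)/2}$.
\end{lem}

\begin{proof}
Take $W=K(\zeta_p)$ with the form $\mathrm{Tr}_{W/K}(\alpha x\bar y)$, where $\alpha$ is totally positive in the maximal real subfield $W^+$. As $W/W^+$ is unramified above $p$, we can choose $\alpha$ so that $\OO_W$ is self-dual at $p$. Let $\mathrm{Ha}$ be the theta series of $\OO_W$, and $\phi$ the component away from $p$ of its Schwartz function. The group $\mu_p$ acts by isometries, and freely on non-zero vectors. So the reduction vanishes for $S\neq0$, and equals $\omega(\gamma)\phi(0)$ for $S=0$.

A $\mu_p$-invariant Schwartz function away from $p$ which vanishes at $0$ is a sum over $\mu_p$ of translates of another one. Such sums are preserved by $G(\af^p)$, and their values at $0$ are divisible by $p$. Hence $G(\af^p)$ acts by a character $\nu$ on the functional $\phi\mapsto\phi(0)$, taken on invariant functions and modulo the maximal ideal of $\bar\Z_p$. The formulas for $\omega$ determine $\nu$.
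\end{proof}

\begin{prop}\label{lift}
Let $U=\prod U_u$ be compact open, with $U_v=G_v^\circ$ for $v\mid p$. Let $\Phi$ be an integral form of weight $p+1$ whose reduction is invariant under $U$ and vanishes for singular $S$. Then some integral cusp form of weight $p+1$ and level $U$ has the same reduction.
\end{prop}

\begin{proof}
Choose a large rational prime $l$ which splits completely in $K$ and is a primitive root modulo $p$. The principal congruence subgroup of $U$ of level $l$ is neat. Its index is prime to $p$, as $p-1>4$. By averaging we may therefore assume that $U$ is neat.

The Shimura variety of level $U$ is a union of connected components of a PEL Shimura variety of dimension $4d$ with good reduction at $p$. Forms of weight $k$ are sections of $\omega_H^{k/2}$, where $\omega_H$ is the determinant of the Hodge bundle, and the canonical weight is $k=4$. We use the toroidal compactifications of \cite{Lan13}, with boundary $D$, and the comparison of algebraic and analytic expansions \cite{Lan12}. Every component of the special fibre contains a totally degenerate cusp.

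By the $q$-expansion principle, $\Phi$ gives a section on the special fibre at some level $U'\subset U$, and this section is $U$-invariant. It descends to level $U$ by \'etale descent, and extends to the boundary by Koecher's principle \cite{Lan16}. The closure of every boundary component contains a totally degenerate cusp, and the singular coefficients vanish. So we obtain a section of $\omega_H^{(p+1)/2}(-D)$. By \cite[Theorem 4.1 and Corollary 4.3]{LS11}, cusp forms modulo $p$ of positive cohomological parallel weight lift to characteristic zero when $p$ is at least the dimension. This applies by (4).
\end{proof}

\subsection{} For the rest of the section let $\fc$, $Q$ and $\rho$ be as in Theorem \ref{bound}, and put $g=g_\rho$ and $\fD=\n_0\fc$. View $V=B$ as a Hermitian plane over $K$, acting on the left, with the reduced norm as form. Its unitary group is
\[
H=\{(y,b)\in K^\times\times B^\times:\ y\bar y=\mathrm{Nrd}\,b\}/F^\times,
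\]
acting by $x\mapsto yxb^{-1}$. We pull $g$ back to $H(\af)$ by $(y,b)\mapsto b$. Let $U_H$ be the group of elements which stabilise $\hat\OO_B$ and map into $U_Q$.

For $u\notin Q$, let $\phi_u$ be the characteristic function of $\OO_{B,u}^2$. For $\q\in Q$ we have $H(F_\q)=GL_2(F_\q)$ and $V_\q^2=M_2(F_\q)\times M_2(F_\q)$. Let $\phi_\q$ be the characteristic function of $U_{H,\q}\times M_2(\OO_{F_\q})$. Then $\phi=\otimes\phi_u$ is fixed by $U_H$ and by the following group $U\subset G(\af)$:
\begin{itemize}
\item $U_u=G_u^\circ$ for $u\nmid\fD Q$;
\item $U_\q$ is the Siegel parahoric subgroup for $\q\mid\fD$;
\item for $\q\in Q$, $U_\q$ consists of the elements of $GL_4(\OO_{F_\q})$ which reduce to $\left(\begin{smallmatrix}1_2&*\\0&*\end{smallmatrix}\right)$.
\end{itemize}
At a split place this is seen most easily after a Fourier transform in the second matrix. The Weil representation then acts on functions on $M_{2\times4}$ by
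\begin{equation}\label{linear}
\omega(h,\gamma)\phi(X)=|\det h|^{-2}|\det\gamma|\,\phi(h^{-1}X\gamma),
\end{equation}
and our $\phi_u$ are given by the same formulas as before.

\subsection{} Let $\cS$ be the $\bar\Z_p$-module of integral cusp forms of weight $p+1$ and level $U$, and $\bar\cS=\cS\otimes\bar\F_p$. We use the following commuting operators.
\begin{itemize}
\item For a place $w\nmid\fD Q$ of $K$ which is split over $F$ or divides $p$, let $\sT_w$ be $\Nm w^{(p-3)/2}$ times the double coset of $m(\diag(\varpi_w,1))$.
\item For $\q\mid\fD$, let $I\subset U_\q$ be the Iwahori subgroup and $U_\q'\subset G_\q^\circ$ the Klingen parahoric containing it. Put $Y_\q=\mathrm{Tr}_I^{U_\q}\circ\mathrm{Tr}_I^{U_\q'}$.
\item For $\q\in Q$, let $Z_\q$ and $W_\q$ be the double cosets of $\diag(\varpi_\q,\varpi_\q,1,1)$ and $\diag(1,1,1,\varpi_\q^{-1})$.
\end{itemize}
Those away from $p$ clearly preserve $\cS$. For $w\mid p$, choose coset representatives $n(b)m(A_0)$. Then
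\[
c_{\sT_w\Phi}(S,A,\gamma)=\Nm w^{(p-3)/2}\sum\psi(\tr {}^t\!\bar ASA\,b)\,|\det A_0|^{(p+1)/2}c_\Phi(S,AA_0,\gamma).
\]
The terms with $|\det A_0|\ge1$ are divisible by $p$. In the others $A_0$ runs over the sublattices of index $\Nm w$, and for each of them $b$ runs over $\Nm w^2$ classes of integral matrices. Hence $\sT_w$ preserves $\cS$, and when ${}^t\!\bar ASA$ is integral we have
\begin{equation}\label{Up}
c_{\sT_w\Phi}(S,A,\gamma)\equiv\sum_{A_0}c_\Phi(S,AA_0,\gamma)\pmod p,
\end{equation}
the sum being over the sublattices of index $\Nm w$ at $w$.

\begin{prop}\label{theta}
There is $\Theta\in\bar\cS\otimes_\F\Lambda$ such that:
\begin{enumerate}
\item $\sT_w\Theta=\tr(\rho(-1)\oplus1\oplus\ep^{-1})(Fr_w)\,\Theta$ for $w\nmid p$;
\item $Y_\q\Theta=0$ for $\q\mid\fD$, while $Z_\q\Theta=\Theta$ and $W_\q\Theta=2\Theta$ for $\q\in Q$;
\item $\prod_{w\mid p}(\sT_w-1)^j\Theta$ is non-zero modulo $t$ for every $j\ge1$.
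\end{enumerate}
\end{prop}

\begin{proof}
The theta lift of an $\OO$-valued function on $H(F)\backslash H(\af)/U_H$ is the sum of its values times the theta series of the translates of $\phi$, weighted by the inverse orders of the stabilisers. It is an integral form of weight two and level $U$. By linearity we can form the reduction of the theta lift of $g$. Let $\Theta$ be its product with the reduction of $\mathrm{Ha}$. This only multiplies the coefficients by $\nu(\gamma)$, and $\nu$ is trivial on $U$.

\emph{Cuspidality.} Fix $A$ and $\gamma$, and let $\phi'$ be the corresponding integral, $U_H$-invariant translate of $\phi$. The coefficient at $S=0$ is $\phi'(0)$ times the weighted sum of the values of $g$. This sum is zero, since $\lambda_f(T_u)\not\equiv\Nm u+1$ for some good $u$ split in $K$.

Let $S$ have rank one. By Witt's theorem the solutions of $(x,x)=S$, if there are any, form one $H(F)$-orbit. The components of such an $x$ span a line $Kx_0$, and the stabiliser of $x$ maps isomorphically onto $x_0^{-1}T_Kx_0\subset G_B$. Unfolding, we write the coefficient as a $\bar\Z_p$-linear combination of the values $g(z(\xi))$. These vanish by Lemma \ref{test}, since $g(z)=0$. Proposition \ref{lift}, applied to the coordinates of $g$ in an $\F$-basis of $\Lambda$, now gives $\Theta\in\bar\cS\otimes\Lambda$.

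\emph{Eigenvalues.} Let $w\nmid p$ lie over $u$, and put $q=\Nm u$. Counting lattices in \eqref{linear} shows that the double coset of $\diag(\varpi_u,1,1,1)$ acts on $\phi_u$ as $qT_u+q+q^2$. The character $\nu$ and the normalisation of $\sT_w$ contribute $q^{-(p-1)/2}q^{(p-3)/2}=q^{-1}$. So $\sT_w$ acts as $T_u+1+q$, which is (1).

For $\q\in Q$, the same model shows, up to powers of $\Nm\q\equiv1$, that $Z_\q$ acts on $\phi_\q$ as a central element of $H(F_\q)$ and that $W_\q$ acts as $\Nm\q+1$.

For $\q\mid\fD$, the trace from $I$ to $U_\q'$ is computed in the Weil representation of $U(1,1)$ on the second variable. The Weil index of $V_\q$ is $-1$. The lattice $\OO_{B,\q}$ has index $\Nm\q^2$ in its dual, and it consists of all vectors of integral norm. So the trace multiplies its characteristic function by $1-\Nm\q\cdot\Nm\q^{-1}=0$. This proves (2).

\emph{Non-vanishing.} The group $G_B(F)$ and the image of $H(\af)$ together cover the kernel of $\eta_{K/F}\circ\mathrm{Nrd}$. Since $\br\not\simeq\br\otimes\eta_{K/F}$, there is $h_0\in H(\af)$ with $g(h_0)\not\equiv0\pmod t$. The coefficients with $S$ non-singular and $\gamma$ in the Levi subgroup are, up to units coming from places away from $p$, the sums
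\[
\sum_{h\in H(\af)/U_H}g(h)\,\phi(h^{-1}y),
\]
where $y$ is any adelic basis of $V$. Away from $p$, let $h_0^{-1}y$ be a basis of $\hat\OO_B$, with first matrix $1$ at the primes of $Q$. Then only the coset of $h_0$ contributes away from $p$. The sum depends on $y_p$ only through the lattice $L$ it spans, and it equals $\sum_{L'\supset L}g(L')$, where $L'$ runs over the self-dual lattices in $V\otimes\Q_p$. Let $L_0$ be the self-dual lattice given by $h_0$.

By \eqref{Up} and the Hecke relations for $GL_2$, the operator $\sT_w^i$ acts modulo $p$ by summing over all sublattices of index $\Nm w^i$. The number of sublattices of a given index in a rank two lattice is $1$ modulo $p$. Hence the coefficient of $\prod_w\sT_w^{i_w}\Theta$ at $L_0$ is the sum of $g(L')$ over those $L'$ with $[L_0:L_0\cap L']_w\le\Nm w^{i_w}$ for all $w$. For $\prod_w\sT_w^{i_w}(\sT_w-1)\Theta$ the condition becomes $[L_0:L_0\cap L']_w=\Nm w^{i_w+1}$.

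In the tree of $G_B(F_v)$ this condition describes a sphere of radius $i+2$. Here $i=2i_w$ if $v$ is inert, and $i=i_w+i_{\bar w}$ if $v$ splits. Summation over this sphere acts on $g$ modulo $t$ as $a_v^i(a_v^2-1)$. So the coefficient of $\prod_w(\sT_w-1)^j\Theta$ at $L_0$ is, modulo $t$ and up to a unit,
\[
g(h_0)\prod_{v\text{ inert}}(a_v^2-1)^j\prod_{v\text{ split}}(a_v-1)^{2j-2}(a_v^2-1).
\]
This is non-zero by \ref{atp}.
\end{proof}

\section{Extensions with Hodge--Tate weights $0,1,p-1,p$}

\subsection{} Let $L/\Q_p$ be finite and unramified, with residue field $k$. Fix a uniformiser $\pi$ and a compatible system of $p$-power roots of $\pi$, and let $\Gamma_\infty\subset\Gamma_L$ be the subgroup fixing them. It surjects onto the tame quotient, so $\Gamma_\infty$ and $\Gamma_L$ have the same Jordan--H\"older constituents on any $\F_p$-representation of $\Gamma_L$.

We use the covariant equivalence between $\F_p$-representations of $\Gamma_\infty$ and \'etale $\varphi$-modules over $k((u))$. A $\varphi$-stable $k[[u]]$-lattice $\fM$ induces lattices in all subquotients. It is \emph{strongly divisible} with \emph{weights} $r_i\in[0,p]$ if there are bases $(e_i)$ and $(m_i)$ of $\fM$ with $\varphi(e_i)=u^{r_i}m_i$.

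Let $P$ be a lattice in a crystalline representation with Hodge--Tate weights in $[0,p]$, and $\fM(P)$ its Kisin module. By \cite[Theorem 4.1]{GLS14}, the lattice $\fM(P)/p$ is strongly divisible, and its weights are the Hodge--Tate weights. Also, $(\fM(P)/u)[1/p]\simeq D_{cris}(P[1/p])$ by \cite{Kis06}. The next lemma is due to Bartlett \cite[\S5]{Bar20}.

\begin{lem}\label{sd}
Let $0\to\fN\to\fM\to\fM'\to0$ be an exact sequence of lattices with $\fM$ strongly divisible. Then $\fN$ and $\fM'$ are strongly divisible, and their weights together are those of $\fM$.
\end{lem}

\begin{proof}
For any lattice $\fM$, let $f_i(\fM)$ be the dimension of the image of $\varphi^{-1}(u^i\fM)\cap\fM$ in $\fM/u$, and let $\delta(\fM)$ be the colength of $k[[u]]\varphi(\fM)$. Choosing a basis adapted to this filtration, we see that $\sum_{i\ge1}f_i\le\delta$. Equality holds exactly when bases as in the definition exist, and then $f_i=\#\{j:r_j\ge i\}$.

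For $i\le p$ we have $\varphi(u\fM)\subset u^i\fM$, which gives $f_i(\fM)\le f_i(\fN)+f_i(\fM')$. For $i>p$ this is trivial, since $f_i(\fM)=0$. As $\delta$ is additive, all these inequalities are equalities.
\end{proof}

\begin{prop}\label{kisin}
Let $P$ be a $\Z_p$-lattice in a crystalline representation $\mathcal V$ of $\Gamma_L$. Assume that:
\begin{itemize}
\item the weights of $\mathcal V$ are $0,1,p-1,p$, each with multiplicity $s$;
\item each of $1$ and $\ep^{-1}$ occurs $s$ times in $P/p$;
\item no eigenvalue of $\varphi^{[L:\Q_p]}$ on $D_{cris}(\mathcal V)$ or on $D_{cris}(\mathcal V^\vee(-p))$ is congruent to $1$.
\end{itemize}
Let $0\to E_0\to E\to\F_p(-1)\to0$ be a $\Gamma_L$-subquotient of a sum of copies of $P/p$.
\begin{enumerate}
\item If $E_0(1)$ is flat and has no constituent $1$ or $\ep$, then $E(1)$ is flat.
\item If $\Gamma_L$ acts trivially on $E_0$, the sequence splits.
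\item A direct summand of $\mathcal V$ whose reduction has only constituents $\ep^{-1}$ has all its weights equal to $1$.
\end{enumerate}
\end{prop}

\begin{proof}
We may replace $P$ by a sum of copies. Take any Jordan--H\"older series of $P/p$, and give each constituent its induced lattice. The lattices in the trivial character have weights in $(p-1)\Z$, and those in $\ep^{-1}$ have weights in $1+(p-1)\Z$. So a trivial constituent has weight $0$ or $p-1$, and a constituent $\ep^{-1}$ has weight $1$ or $p$.

A trivial constituent of weight $0$ would give an eigenvalue congruent to $1$ on $D_{cris}(\mathcal V)$. A constituent $\ep^{-1}$ of weight $p$ would give a trivial constituent of weight $0$ in the reduction of $P^\vee(-p)$. Both are excluded. Counting with Lemma \ref{sd}, we find that \emph{the constituents $1$ have weight $p-1$, the constituents $\ep^{-1}$ have weight $1$, and all others have weights in $\{0,p\}$}. Taking for $P$ a direct sum of lattices proves (3).

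Let $0\to\fN\to\fM\to\fM'\to0$ be the lattices induced in $E_0$, $E$ and $\F_p(-1)$. Then $k[[u]]\varphi(\fM')=u\fM'$. We will use \cite[Lemma 5.4.2]{GLS15}: for a character $\chi$, the map $H^1(\Gamma_L,\chi)\to H^1(\Gamma_\infty,\chi)$ is injective unless $\chi=\ep$, in which case its kernel is spanned by the Kummer class of $\pi$. By Shapiro's lemma and d\'evissage, restriction is then injective for every module with no constituent $1$ or $\ep$.

In case (1), the weights $r_i$ of $\fN$ lie in $\{0,p\}$. Let $\fN_1$ be the lattice spanned by the $u^{-r_i/p}e_i$. Then
\[
k[[u]]\varphi(\fN_1)=\fN,\qquad u\fN_1\subset\fN\subset\fN_1 .
\]
Put $\fM_1=\fM+\fN_1$. The span of $\varphi(\fM_1)$ lies in $\fM$, contains $\fN$, and maps onto $u\fM'$. So it contains $u\fM_1$. Thus $0\to\fN_1\to\fM_1\to\fM'\to0$ is an exact sequence of Kisin modules of height at most one. By \cite[Theorem 2.3.5]{Kis06}, the sequence $0\to E_0(1)\to E(1)\to\F_p\to0$ agrees on $\Gamma_\infty$ with a sequence of flat $\Gamma_L$-modules. Restriction to $\Gamma_\infty$ is fully faithful on flat modules \cite[Theorem 3.4.3]{Bre02}, so the outer terms agree on $\Gamma_L$. By the injectivity of restriction, the two extension classes agree as well.

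In case (2), all weights of $\fM$ are positive, so $u^{-1}\varphi$ preserves $\fM$. It is \'etale on $\fM'$ and maps $\fN$ into $u^{p-2}\fN$. Iterating it on a linear section of $\fM\to\fM'$ therefore gives a $\varphi$-equivariant section in the limit. So $E$ splits over $\Gamma_\infty$, and its class in $H^1(L,E_0(1))=L^\times\otimes E_0$ lies in $\pi\otimes E_0$. This holds for $\pi=p$ and for $\pi=p(1+p)$, which are independent modulo $p$-th powers. The class is therefore zero.
\end{proof}

\section{The congruence argument}

\subsection{} We now prove Theorem \ref{bound}, keeping the notation of Section 5. Let $\cS^\circ$ be the direct summand of $\cS$ on which the residual eigenvalues of $\sT_w$ ($w\nmid p$), $Y_\q$, $Z_\q$ and $W_\q$ are those of $\Theta$, and on which $\sT_w-1$ is invertible for every $w\mid p$. By Proposition \ref{theta}(3), the projection of $\Theta$ to $\cS^\circ$ is non-zero modulo $t$, so its annihilator in $\Lambda$ is zero.

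Let $\mathbf T$ be the $\OO$-algebra generated by the $\sT_w$, $w\nmid p$, acting on $\cS^\circ$. It is local, reduced and finite flat over $\OO$. Its action on the projection of $\Theta$ defines a homomorphism $\mathbf T\to\Lambda$.

\begin{prop}\label{galois}
Let $\Pi$ be a cuspidal representation contributing to $\cS^\circ$. There is a semisimple $r:\Gamma_K\to GL_4(\bar\Q_p)$ such that $\tr r(Fr_w)$ is the eigenvalue of $\sT_w$ for $w\nmid p$, with the following properties.
\begin{enumerate}
\item Its semisimplified reduction is $\br(-1)\oplus1\oplus\ep^{-1}$, and at each $w\mid p$ it satisfies the hypotheses of Proposition \ref{kisin}.
\item No one-dimensional constituent of $r$ reduces to $\ep^{-1}$.
\item For a complex conjugation $\iota$, there is a non-degenerate symmetric pairing such that $\langle r(\sigma)x,r(\iota\sigma\iota)y\rangle=\ep^{-p}(\sigma)\langle x,y\rangle$.
\item It is unramified outside $p\fD Q$.
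\item At $\q\mid\fD$ inertia acts unipotently, and the monodromy has rank at most one.
\item At a place above $Q$ it is the sum of an unramified representation with Frobenius eigenvalues congruent to $1$, and a representation on which a Frobenius lift has eigenvalues congruent to $\alpha_\q^{\pm1}$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Theorem 2.5.2]{Mok15}, $\Pi$ lies in the packet of a parameter $\boxplus\,\pi_j\boxtimes[d_j]$, with $\pi_j$ cuspidal and conjugate self-dual. At the real places $\Pi$ is a holomorphic discrete series with infinitesimal character $(\pm\frac p2,\pm\frac{p-2}2)$. So the $\pi_j$ are regular algebraic up to twist. They are tempered, and have Galois representations satisfying local-global compatibility at every finite place \cite[Theorem 2.1.1]{BLGGT14}, \cite{Car12,Car14}. A suitably twisted sum of these is $r$. It is crystalline above $p$ with weights $0,1,p-1,p$, and $r^\iota\simeq r^\vee(-p)$.

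(1) The reduction is given by Chebotarev's theorem, and the multiplicities of $1$ and $\ep^{-1}$ at $w\mid p$ by \ref{atp}. By the Satake isomorphism, the trace of the crystalline Frobenius at $w$ is the eigenvalue of $\sT_w$. If $w$ is inert this holds up to an integer multiple of $\Nm w^{(p-3)/2}$. Since the weight $0$ occurs once, at most one Frobenius eigenvalue is a unit. As $\sT_w\not\equiv1$, none is congruent to $1$. The condition on $r^\vee(-p)$ is the same statement at $\bar w$.

(2) Such a constituent would have all its weights equal to $1$, by Proposition \ref{kisin}(3). It would be $\ep^{-1}$ times a character of finite order, with Frobenius eigenvalues of absolute value $\Nm w$. But $\Pi$ is unitary, so at good split places the eigenvalues of $r(Fr_w)$ have absolute value at least $\Nm w^{(p-3)/2}$.

It follows that all $d_j$ equal $1$. Indeed, a summand $\pi_j\boxtimes[d_j]$ with $\pi_j$ a character and $d_j>1$ contradicts (2). A summand with $\pi_j$ on $GL_2$ and $d_j=2$ is impossible, because $\br(-1)$ occurs once in the reduction. So $\Pi$ is tempered, and $r$ corresponds to the base change of its local parameters. These are compatible with parabolic induction and with cuspidal supports \cite{Moe07}.

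(3) This is the sign theorem \cite{BC11}, applied to each $\pi_j$.

(4) A tempered representation with a vector fixed by a special maximal compact subgroup is a constituent of a unitary unramified principal series. Its base change is unramified.

(5) Put $q=\Nm\q$. As $\Pi_\q$ has Iwahori-fixed vectors, inertia acts unipotently. If the monodromy has rank at least two, its Jordan type is $(4)$, $(3,1)$ or $(2,2)$. In the first case $\Pi_\q$ is the Steinberg representation, which has no $U_\q$-fixed vector. In the second, the parameter is conjugate symplectic, so its one-dimensional summand is the unramified quadratic character. Then $-q^p$ is an eigenvalue of Frobenius over $K_\q$. The residual eigenvalues are $1$ and $q^2$, so $q\equiv-1\pmod p$, which is excluded.

In the third case $\Pi_\q$ is a constituent of the representation induced from an unramified twist of the Steinberg representation of $GL_2(K_\q)$. Consider the finite Hecke algebra of $G_\q^\circ$, of type $B_2$, with generators $T_1,T_2$ and parameters $q^2,q$. Here $Y_\q=(1+T_1)(1+T_2)$. The Iwahori invariants of the induced representation form the module induced from the character $T_1\mapsto-1$. Its only constituent with $U_\q$-fixed vectors is the two-dimensional one, and $Y_\q$ acts on the fixed line by $q^2+q$. This is a unit, whereas $Y_\q\equiv0$ on $\cS^\circ$.

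(6) As $Z_\q$ is invertible on $\cS^\circ$, the vectors of $\Pi$ in $\cS^\circ$ inject into the Jacquet module for $P$ \cite[\S4.1]{Cas}. This module therefore has a constituent $\sigma_1\otimes\sigma_2$ with $\sigma_2$ spherical. From $W_\q\equiv2$ we see that the inverses of the two Frobenius eigenvalues attached to $\sigma_2$ have sum congruent to $2$. The residual eigenvalues of $r$ are $\alpha_\q,\alpha_\q^{-1},1,1$, and $\alpha_\q\neq1$. So $\sigma_2$ accounts for $1,1$, and $\sigma_1$ for $\alpha_\q^{\pm1}$. Since $\Nm\q\equiv1$, their cuspidal supports are disjoint and unlinked. Hence $\Pi_\q$ is the full induced representation, and (6) follows.
\end{proof}

\subsection{} Let $r_i$ be the representations attached to the eigensystems of $\mathbf T$. Enlarge $\OO$ so that they and their constituents are defined over $\OO[1/p]$. Let $\cR$ be the $\mathbf T$-algebra generated by $\Gamma_K$ in $\prod\mathrm{End}(r_i)$. The trace on $\cR$ takes values in $\mathbf T$, and its image in $\Lambda$ is the trace of $\rho(-1)\oplus1\oplus\ep^{-1}$.

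The adjoint for the pairings in Proposition \ref{galois}(3) is the anti-involution of $\cR$ with $\sigma^\dagger=\ep^{-p}(\sigma)\iota\sigma^{-1}\iota$. It exchanges the residual constituents $\ep^{-1}$ and $1$. Choose $y\in\cR$ with $y^\dagger=-y$, acting as $1$, $-1$, $0$ on $\ep^{-1}$, $1$, $\br(-1)$ respectively. Its spectral projectors $e_0,e_1,e_2$ are orthogonal idempotents attached to these three constituents, and $e_0^\dagger=e_1$.

By \cite[Theorem 1.4.4 and Proposition 1.5.1]{BC09}, we have $e_0\cR e_0=e_1\cR e_1=\mathbf T$ and $e_2\cR e_2=M_2(\mathbf T)$. In $\cR_\Lambda=\cR\otimes_{\mathbf T}\Lambda$ we have
\begin{equation}\label{gma}
e_i\cR_\Lambda e_j\cR_\Lambda e_i=0\qquad(i\neq j),
\end{equation}
and the diagonal blocks give the representations $\ep^{-1}$, $1$ and $\rho(-1)$.

Put $\mathcal B=(1-e_0)\cR e_0$. It is a faithful $\mathbf T$-module, by Proposition \ref{galois}(2). Its number of generators is at most a constant $C_0$ depending only on $\br$, $K$, $\fc$ and $m$. To see this, let $J$ be the radical of $\cR\otimes_{\mathbf T}\F$. Then $J^3=0$ by \eqref{gma}. The dimension of $J/J^2$ is bounded in terms of the groups $\mathrm{Ext}^1$ between the three constituents, with ramification restricted to $p\fD Q$. Each prime of $Q$ adds a bounded amount to their dimensions.

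\subsection{} By \eqref{gma}, $\mathcal B_\Lambda=\mathcal B\otimes_{\mathbf T}\Lambda$ is a submodule of $\cR_\Lambda e_0$, with quotient $\Lambda(-1)$. The quotient of $\mathcal B_\Lambda$ by the submodule generated by $e_1\mathcal B_\Lambda$ has the form $\rho(-1)\otimes_\Lambda Y_2$. Its quotient by the submodule generated by $e_2\mathcal B_\Lambda$ is a module $Y_1$ with trivial Galois action. Pushing out along a linear form $\lambda:Y_i\to\Lambda$ gives an extension $E_\lambda$ of $\Lambda(-1)$. We obtain $\Lambda$-linear maps
\[
\mathrm{Hom}(Y_2,\Lambda)\to H^1(K,\rho),\qquad \mathrm{Hom}(Y_1,\Lambda)\to H^1(K,\Lambda(1)).
\]
They are injective: if $E_\lambda$ splits, then $\mathcal B$ acts on it as zero, and so $\lambda=0$.

Each $E_\lambda$ is an $\cR/p$-module, and $\cR$ is a direct summand of a lattice in $\bigoplus r_i^{\oplus4}$. So Proposition \ref{kisin} applies at each $w\mid p$ to the preimage of $\F_p(-1)$ in $E_\lambda$. All the classes $[E_\lambda]$ are unramified outside $p\fD Q$.

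For $\q\mid\fD$, let $\sigma_\q$ generate the pro-$p$ tame inertia, and put $\mathsf n=\sigma_\q-1\in\cR$. It has rank at most one on each $r_i$, so $\mathsf nx\mathsf n=\tr(\mathsf nx)\mathsf n$ for all $x\in\cR$. We can choose $x\in e_2\cR_\Lambda e_2$ with $\tr(\mathsf nx)=N_\q$. On $E_\lambda$ we then have
\begin{equation}\label{rankone}
\mathsf nx\mathsf n=N_\q\mathsf n .
\end{equation}

\begin{lem}\label{Y2}
The module $Y_2$ is killed by $t^{2a}$.
\end{lem}

\begin{proof}
The class $[E_\lambda]$ is flat at $p$, by Proposition \ref{kisin}(1) and \ref{atp}. At $\q\mid\fD$, the element $x$ maps $E_\lambda$ into $\rho(-1)$. So \eqref{rankone} gives $N_\q\mathsf nE_\lambda\subset\mathsf n\rho(-1)$, which means that $N_\q[E_\lambda]$ is unramified. Multiplication by $N_\q$ sends the inertia invariants of $\rho$ into the line $\Lambda(1)$. Hence $N_\q^2[E_\lambda]$ lies in $H^1_{ord}$.

It follows that $t^{2a}[E_\lambda]\in\Sel_\fc(\rho)$, and this group is zero by Lemma \ref{sellem}. So $t^{2a}$ kills $\mathrm{Hom}(Y_2,\Lambda)$, and therefore $Y_2$.
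\end{proof}

\begin{lem}\label{Y1}
The module $Y_1$ is killed by $t^a$.
\end{lem}

\begin{proof}
The class $[E_\lambda]$ is trivial at $p$, by Proposition \ref{kisin}(2). It is unramified above $Q$, by Proposition \ref{galois}(6), since Frobenius acts unipotently on $E_\lambda$. At $\q\mid\fD$, the element $x$ acts as zero on $E_\lambda$, so $N_\q[E_\lambda]$ is unramified by \eqref{rankone}.

We claim that the class descends to $F$. Let $y\in e_1\cR e_0$, so that $y^\dagger\in e_1\cR e_0$ as well. For $v$ in the line $e_0r_i$, the symmetry of the pairing gives $\langle yv,v\rangle=\langle y^\dagger v,v\rangle$. Since the pairing between $e_1r_i$ and $e_0r_i$ is perfect, $y^\dagger=y$. The class is represented by the cocycle $b(\sigma)=\ep(\sigma)\lambda(e_1\sigma e_0)$, and $\ep^p=\ep$ in $\Lambda$. The identity $e_1\sigma^\dagger e_0=e_1\sigma e_0$ becomes $b(\iota\sigma\iota)=-b(\sigma)$. As $\ep(\iota)=-1$, the class is fixed by $\mathrm{Gal}(K/F)$, which proves the claim.

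Thus $t^a[E_\lambda]$ is an element of $H^1(F,\Lambda(1))=F^\times\otimes\Lambda$ whose valuations are all zero and which is locally trivial above $p$. It vanishes because $F$ is $p$-rational.
\end{proof}

\subsection{End of the proof} The two lemmas say that
\[
t^{2a}e_2\mathcal B_\Lambda\subset e_2\cR_\Lambda e_1\mathcal B_\Lambda,\qquad t^{a}e_1\mathcal B_\Lambda\subset e_1\cR_\Lambda e_2\mathcal B_\Lambda .
\]
By \eqref{gma}, $t^{3a}$ kills $\mathcal B_\Lambda$. The Fitting ideal of $\mathcal B_\Lambda$ therefore contains $t^{3aC_0}$. On the other hand $\mathcal B$ is faithful over $\mathbf T$, so its Fitting ideal is zero, and Fitting ideals commute with base change. Hence $t^{3aC_0}=0$ in $\Lambda$, that is, $n\le3aC_0$. This proves Theorem \ref{bound}, and with it Theorems \ref{ribet} and \ref{main}. \qed

\section{A remark on non-vanishing}

Theorem \ref{ribet} also allows one to replace the analytic hypotheses of Theorem \ref{main} by algebraic ones.

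\begin{corol}
Assume (1)--(6). In the definite case, if $\Sel(K,A(f))$ is finite then $L(f_K,1)\neq0$. In the indefinite case, if $\Sel(K,A(f))$ has corank one then $L'(f_K,1)\neq0$.
\end{corol}

\begin{proof}
The periods and classes of \cite[\S6]{Tam}, indexed by products of $2k$-admissible primes, form a bipartite Euler system for $T(f)/\varpi^k$. It is of odd type by the hypothesis on the corank, and free by the argument of \cite[Lemma 3.3.6]{How06}. Lemma \ref{sellem} holds with $2k$-admissible primes, so one of its levels is a core level. The period there is a unit by Theorem \ref{ribet}.

Write $\Sel(K,T(f)/\varpi^k)\simeq(\OO/\varpi^k)^e\oplus N_k\oplus N_k$ with $e\in\{0,1\}$, and let $s_k$ be the length of $N_k$. By \cite[Theorem 2.5.1]{How06}, $a(f)$ generates $\varpi^{s_k}\OO/\varpi^k$ in the definite case, and $c$ generates $\varpi^{s_k}\Sel(K,T(f)/\varpi^k)$ in the indefinite case. The $s_k$ are bounded, so $a(f)\neq0$, respectively $c\neq0$. We conclude by the formulas of \cite{Zh04}.
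\end{proof}

\end{document}
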